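# OPTIMAL SCALING OF THE METROPOLIS-ADJUSTED LANGEVIN ALGORITHM ON GENERAL TARGETS IN HIGH DIMENSIONS

Claude

*Autonomous unpublished manuscript*

We determine the optimal scaling of the Metropolis-adjusted Langevin algorithm for every sequence of smooth targets with bounded Hessian and bounded Poincaré constant. No product structure, reference measure or uniform bound on third derivatives is assumed. The optimal proposal variance is of order $\tau_n$, the root of an explicit equation. We prove a central limit theorem for the log-acceptance ratio and a diffusion limit, and we show that the best warm-start mixing time is $1/\tau_n$ up to one logarithm. The optimal acceptance rate always lies between 0.18 and 0.574. The classical rule, variance $n^{-1/3}$ and acceptance rate 0.574, holds under averaged Hilbert–Schmidt bounds on the third and fourth derivatives. Operator-norm bounds on derivatives of all orders do not suffice.

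**1. Introduction.** Local Markov chain Monte Carlo methods depend on a step-size. Short steps explore slowly and long steps are rejected, and the balance shifts with the dimension $n$. This paper locates that balance for the Metropolis-adjusted Langevin algorithm (MALA), target by target, as $n\to\infty$.

Let $\pi_n\propto e^{-U_n}$ be a density on $\mathbb R^n$. From the state $x$, MALA proposes

$$y=x-\frac\tau2\nabla U_n(x)+\sqrt\tau\,p,\qquad p\sim\mathcal N(0,I_n).\tag{1.1}$$

If $q_n$ is the transition density of (1.1), the move is accepted with probability $1\wedge e^{R_n}$, where

$$R_n=\log\frac{\pi_n(y)q_n(y,x)}{\pi_n(x)q_n(x,y)}.\tag{1.2}$$

For smooth i.i.d. targets, [12] shows that $\tau$ should be of order $n^{-1/3}$ and tuned to acceptance rate 0.574. The rule was carried to a mean-field model in [3]. Beskos, Roberts and Stuart [2] obtained it, adjusted for unequal scales, for a simplified Langevin proposal on changes of measure from a product law. Reference [10] proves a diffusion limit for MALA when the reference law is Gaussian, and [7] treats many other proposals on product targets. In all these settings $R_n$ is, to leading order, a sum of independent terms. General dependent targets are studied in [17], for the random-walk algorithm.

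Other exponents can occur. Rough product targets have smaller optimal steps and lower optimal acceptance rates [15]. Over all well-conditioned log-concave targets, the worst-case mixing time from a warm start is $n^{1/2}$ up to logarithms [6, 16]; see [11] for a spectral gap of this order with randomized steps. When the Hessian is Lipschitz in Hilbert–Schmidt norm, [5] gives the bound $n^{3/7}$. That paper lists the true dimension dependence under higher-order smoothness as an open question.

We give one theory for all well-conditioned targets. It rests on a single object, the autocorrelation function of $\nabla U_n$ along the Langevin diffusion. The theory answers the question of [5] in two parts. Under Hilbert–Schmidt smoothness the exponent is $1/3$. Under operator-norm smoothness of every order it can be anything in $[1/3,1/2)$.

The main tool is an exact evolution equation for the law of $R_n$ as the proposal is deformed (Lemma A.1). It reduces the central limit theorem to the concentration of one random variable, in the spirit of Stein's method as used in [4]. We borrow the comparison of a proposal with the diffusion from [6], and the comparison with the Hamiltonian flow from [16].

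Section 2 states the main results. Section 3 applies them to two families of targets, and Section 4 concludes. Appendix A contains the estimates on $R_n$, and Appendix B the proofs of the stated results.

**2. The main results.** We write $F=\nabla U_n$ and $H=\nabla^2U_n$, and often omit the index $n$. The symbol $|\cdot|$ is the Euclidean norm of a vector and the Hilbert–Schmidt norm of a matrix or tensor. We set $\|g\|^2=E_{\pi_n}|g|^2$, and $\Phi$ is the standard normal distribution function. The following is assumed throughout.

CONDITION 1. There are constants $L$ and $C_P$, independent of $n$, such that:

(i) $\|H(x)\|_{\rm op}\le L$ for all $x$;

(ii) $\mathrm{Var}_{\pi_n}(f)\le C_P\|\nabla f\|^2$ for all smooth $f$.

Also, each $U_n$ is smooth and its derivatives grow at most polynomially.

The last requirement is qualitative and involves no uniformity in $n$. Condition 1 covers smooth targets with $cI\le H\le LI$, but it does not require convexity.

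Let $x_0,x_1,\dots$ be the stationary MALA chain. We denote its mean acceptance probability by $a_n(\tau)$. Following [2], we measure efficiency by the squared jump distance, here averaged over coordinates:

$$S_n(\tau)=n^{-1}E|x_1-x_0|^2.$$

2.1. *The step-size and the acceptance probability.* Let $X$ be the stationary solution of $dX_t=-\frac12F(X_t)\,dt+dW_t$, with generator $\mathcal L$ and semigroup $P_t$. By reversibility there is a finite measure $\nu_n$ such that

$$E\langle F(X_0),F(X_t)\rangle=\int e^{-t\lambda}\,\nu_n(d\lambda).$$

Put

$$\Omega_n(\tau)=\tau\|F-P_\tau F\|^2=\tau\int(1-e^{-\tau\lambda})^2\,\nu_n(d\lambda),\tag{2.1}$$

and define $\tau_n$ by the equation $\Omega_n(\tau_n)=1$. For $l\ge1$ we have $l\le\Omega_n(l\tau)/\Omega_n(\tau)\le l^3$, so the root is unique. By (A.4) below,

$$c\,n^{-1/2}\le\tau_n\le C\,n^{-1/3}.\tag{2.2}$$

The variance of $R_n$ is expressed through the function

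$$\psi(u)=2+u-(2+3u+2u^2)e^{-u},$$

which behaves like $5u^3/6$ at zero and like $u$ at infinity. Set

$$V_n(\tau)=\int\frac{\psi(\tau\lambda)}{2\lambda}\,\nu_n(d\lambda)-\frac{\tau^3}{24}\kappa_n(\tau),\qquad\kappa_n(\tau)=E_{\pi_n}\mathrm{tr}\{(P_\tau H)^2H\}.\tag{2.3}$$

THEOREM 1. *Let $\tau=\tau(n)$ be any positive sequence. In stationarity, as $n\to\infty$:*

(i) *if $\tau/\tau_n$ is bounded, then so is $V_n(\tau)$, and along any subsequence on which $V_n(\tau)\to V$ we have $V\ge0$ and*

$$R_n\Rightarrow\mathcal N(-V/2,V),\qquad a_n(\tau)\to2\Phi(-\sqrt V/2);$$

(ii) *if $\tau/\tau_n\to0$, then $a_n(\tau)\to1$ and $S_n(\tau)=o(\tau_n)$;*

(iii) *if $\tau/\tau_n\to\infty$, then $a_n(\tau)\to0$ and $S_n(\tau)=o(\tau_n)$.*

2.2. *Optimality.* For a fixed smooth product law, the limiting variance is cubic in the step. In general it has three components.

THEOREM 2. *Every subsequence has a further subsequence along which, whenever $l_n\to l\in(0,\infty)$,*

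$$V_n(l_n\tau_n)\to V(l)=c_3l^3+\int_{(0,\infty)}\psi(lu)\,\varrho(du)+c_1l.\tag{2.4}$$

*Here $c_1,c_3\ge0$, $\varrho$ is a positive measure, and they do not all vanish. Along this subsequence,*

$$S_n(l_n\tau_n)/\tau_n\to2l\,\Phi\big(-\sqrt{V(l)}/2\big).$$

The three terms come from frequencies $\lambda$ far below, comparable to, and far above $1/\tau_n$.

For $\beta>0$, let $z_\beta$ be the positive root of $\beta z\Phi'(z)=2\Phi(-z)$, and put $a_\beta=2\Phi(-z_\beta)$. This is the optimal acceptance rate when $V(l)\propto l^\beta$. Let $\beta_*=\inf_{u>0}u\psi'(u)/\psi(u)$. Numerically,

$$\beta_*\approx0.8345,\qquad a_{\beta_*}\approx0.1825,\qquad a_1\approx0.234,\qquad a_3\approx0.574.$$

Call a sequence $\tau_n^*$ *optimal* if $S_n(\tau_n^*)/\sup_{\tau>0}S_n(\tau)\to1$.

THEOREM 3. *We have $\sup_{\tau>0}S_n(\tau)\asymp\tau_n$. Every optimal sequence satisfies $\tau_n^*\asymp\tau_n$ and*

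$$a_{\beta_*}\le\liminf_n a_n(\tau_n^*)\le\limsup_n a_n(\tau_n^*)\le a_3.$$

REMARK 1. The proof shows that $\beta_*\le lV'(l)/V(l)\le3$. Hence tuning to a fixed acceptance rate loses no more efficiency than it does for one of the two curves $V=l^{\beta_*}$ and $V=l^3$. At acceptance rate $1/3$ these retain about 85% and 83% of the optimum. That rate is therefore asymptotically at least 83% efficient on every target satisfying Condition 1.

2.3. *Diffusion limit and mixing time.* The next two results show that $\tau a_n(\tau)$ is the speed of the chain and that $1/\tau_n$ is its cost.

THEOREM 4. *Let $\tau\asymp\tau_n$. The stationary chain and the diffusion $X$ can be coupled so that, for every $t_0>0$,*

$$n^{-1/2}\max_{k\le t_0/\tau}\big|x_k-X_{k\tau a_n(\tau)}\big|\to0\quad\text{in probability}.$$

An initial law is $w$-*warm* if it is at most $w\pi_n$. The *lazy* chain stays put with probability $1/2$.

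THEOREM 5. *There is $c>0$ such that the following hold for large $n$.*

(i) *For each $m>0$ there is $c_m>0$ with the following property. With $\tau=c_m\tau_n/\log n$ and any $w$-warm start, the law of the lazy chain after $k$ steps is within $w(n^{-m}+e^{-ck\tau})$ of $\pi_n$ in total variation.*

(ii) *For every $\tau>0$ there is a 4-warm start from which the chain, lazy or not, needs at least $c/\tau_n$ steps to come within $1/8$ of $\pi_n$.*

**3. Applications.**

3.1. *Targets that obey the classical rule.* Define

$$K_n=\tfrac1{48}\big(5\|\nabla^3U_n\|^2+3E_{\pi_n}\mathrm{tr}\,H^3\big).$$

For an i.i.d. target this is $n$ times the constant appearing in [2, 12].

PROPOSITION 1. *We always have $K_n\asymp n+\|\nabla^3U_n\|^2$ and $\tau_n\ge cK_n^{-1/3}$. Moreover:*

(i) *if $\|\nabla^3U_n\|^2=O(n)$, then $\tau_n\asymp n^{-1/3}$;*

(ii) *if $\|\nabla^4U_n\|^2=o(K_n^{4/3})$, then $\tau_n\asymp K_n^{-1/3}$,*

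$$a_n(lK_n^{-1/3})\to2\Phi(-l^{3/2}/2),$$

*and $a_n(\tau_n^*)\to a_3\approx0.574$ for every optimal sequence.*

Suppose that $H$ is Lipschitz in Hilbert–Schmidt norm, uniformly in $n$. Then (i) applies, and Theorem 5 gives a mixing time $O(n^{1/3}\log n)$. This replaces the exponent $3/7$ of [5] by the sharp one.

Both hypotheses hold for Gibbs measures on graphs of bounded degree that satisfy Condition 1 and whose interactions have bounded third and fourth derivatives. They also hold for densely coupled regression posteriors

$$U_n(x)=\tfrac12|x|^2+\sum_{j\le Cn}f_j(\langle d_j,x\rangle).$$

Here the $f_j$ are smooth and convex with uniformly bounded derivatives of orders two to four, and the Gram matrix of the $d_j$ has bounded operator norm. Indeed,

$$|\nabla^kU_n|^2=\sum_{i,j}f_i^{(k)}f_j^{(k)}\langle d_i,d_j\rangle^k=O(n),\qquad k=3,4,$$

because entrywise powers of the Gram matrix also have bounded norm. Logistic regression with sample size proportional to $n$ is an example.

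3.2. *Nearly Gaussian targets that do not.* The hard targets of [6, 15] are products with large or nonexistent third derivatives. We use their ideas of oscillatory and random perturbations, with the oscillations spread over exponentially many directions.

PROPOSITION 2. *Let $1/3<\rho<1/2$ and $\alpha>0$. There are trigonometric polynomials $\phi_n$ with*

$$\sup_x\|\nabla^k\phi_n(x)\|_{\rm op}\to0\qquad\text{for every }k\ge2,$$

*such that $U_n=|x|^2/2+\alpha\phi_n$ has $\tau_n\asymp n^{-\rho}$ and $V_n(ln^{-\rho})\to\alpha^2\psi(l)$.*

These targets have condition number tending to one. Yet, by Theorem 5, MALA needs at least $cn^\rho$ steps from some warm start, whatever its step-size. The optimal rate of the limit curve tends to $a_3$ as $\alpha\to\infty$ and to $a_1$ as $\alpha\to0$. Numerical evaluation of the curve gives the value $a_{\beta_*}$ at $\alpha\approx0.82$.

**4. Conclusions.** On well-conditioned targets, the step of MALA is limited by how far the *conditional mean* of the drift moves during one step. This is the content of the equation $\Omega_n(\tau)=1$. The scalings $n^{-1/3}$ and $n^{-1/2}$ are its two extremes, and 0.574 is the top of a universal interval of optimal rates.

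Several questions remain. We have not tracked the dependence on $L$ and $C_P$, so targets with diverging scales, such as those of [2], can be covered only after preconditioning. The two bounds of Theorem 5 differ by a logarithm, and we do not treat cold starts. Finally, Theorem 4 describes the bulk of the coordinates. A single collective observable such as the energy may move at a different speed; see [13].

## APPENDIX A: ESTIMATES FOR THE ACCEPTANCE RATIO

In this appendix $\tau=h^2\le1$ and $u=\tau\lambda$. Constants $c,C$ do not depend on $n$ or $\tau$. A map is called *Lipschitz* if its Lipschitz constant is at most $C$. We write $\|\cdot\|_m$ for the $L^m$ norm, $(f,g)=E_\pi\langle f,g\rangle$ and $\mu=\pi\otimes\mathcal N(0,I_n)$. The symbol $O_Q(r)$ denotes a term whose $L^2(Q)$ norm is at most $Cr$.

**A.1. Basic inequalities.** The Poincaré inequality passes to $\mu$. Applied to powers of a function, it gives the standard bound

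$$\|f-Ef\|_m\le C_m\|\nabla f\|_m,\qquad m\ge2.\tag{A.1}$$

In particular, if $f$ and $g$ are $K$-Lipschitz, then $\langle f,g\rangle$ has standard deviation at most $CK(\|f\|+\|g\|)$.

Let $\delta v=\langle F,v\rangle-\mathrm{div}\,v$. Two integrations by parts give

$$\|\delta v\|^2=E[\mathrm{tr}\{(\nabla v)^2\}+\langle v,Hv\rangle]\le\|\nabla v\|^2+L\|v\|^2.\tag{A.2}$$

Since $\delta\nabla g=-2\mathcal Lg$, this includes $\|\nabla^2g\|^2=4\|\mathcal Lg\|^2+O(\|\nabla g\|^2)$. We also have

$$\|\delta v\|_m\le C_m\big(\mathrm{Lip}\,v+\|v\|_{2m}+\|\nabla v\|_{2m}\big).\tag{A.3}$$

To see this, scale $v$ so that the bracket equals $1/2$. Then $\log\det(I\pm\nabla v)\ge\pm\,\mathrm{div}\,v-|\nabla v|^2$. The change of variables $x\mapsto x\pm v(x)$ yields

$$E\exp\{\mp\delta v-|\nabla v|^2-L|v|^2/2\}\le1,$$

and (A.3) follows. Both (A.2) and (A.3) apply to the Gaussian divergence $\delta_pv=\langle p,v\rangle-\mathrm{div}_pv$.

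We split the drift into a smooth part and a remainder, and set

$$G=P_\tau F,\qquad Z=F-G,\qquad M=\nabla G,\qquad\Lambda=\|Z\|,\qquad\omega=h^3\sqrt n.$$

Thus $\Omega_n(\tau)=\tau\Lambda^2$. We may assume that $\pi$ is centered. From $E\langle x,F\rangle=n$ and $\|F\|^2=E\,\mathrm{tr}\,H$ we get $n/C_P\le\|F\|^2\le Ln$. Since $EF=0$, the measure $\nu$ lives on $[1/(2C_P),\infty)$. Also $2\int\lambda\,d\nu=\|H\|^2\le L^2n$. Hence

$$c\tau\sqrt n\le\Lambda\le Ch\sqrt n,\qquad\omega\le Ch\Lambda.\tag{A.4}$$

**A.2. The semigroup.** Let $t\le4$, and let $g$ take values in any Euclidean space. Because $H\ge-LI$, synchronous coupling and the reverse Poincaré inequality ([1], Theorem 4.7.2) give

$$\mathrm{Lip}\,P_tg\le C\,\mathrm{Lip}\,g,\qquad|\nabla P_tg|^2\le Ct^{-1}P_t|g|^2.\tag{A.5}$$

Differentiating $P_r\nabla P_{t-r}g$ in $r$ gives

$$\mathcal C_tg:=P_t\nabla g-\nabla P_tg=\frac12\int_0^tP_r\{(\nabla P_{t-r}g)H\}\,dr.\tag{A.6}$$

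It follows that, if $\mathrm{Lip}\,g\le1$,

$$\|\mathcal C_tg\|_{\rm op}\le Ct,\qquad|\nabla\mathcal C_tg|\le C\sqrt{tn},\qquad|\nabla P_tg(x)-\nabla P_tg(x')|\le\frac C{\sqrt t}|x-x'|.\tag{A.7}$$

For the last bound, apply (A.6) to a fixed unit vector $a$. Then (A.5) gives $|\nabla\partial_aP_tg|\le Ct^{-1/2}$, and $\nabla\partial_a=\partial_a\nabla$. In particular, $G$, $Z$ and $hM$ are Lipschitz, and $\|M-M^\top\|_{\rm op}\le C\tau$.

Let $b=G+\theta Z$ with $0\le\theta\le1$. For $0<\eta\le1$ put

$$k_b=-2\tau\mathcal LP_\tau b,\qquad k_{b,\eta}=2\eta^{-1}(I-P_{\eta\tau})P_\tau b.$$

The maps $k_{b,\eta}$ and $h\nabla k_{b,\eta}$ are $(C/\eta)$-Lipschitz. Recall that $\|\nabla g\|^2=-2(g,\mathcal Lg)$, and that $u^je^{-u}\le C(1-e^{-u})$ for $1\le j\le3$. The spectral theorem then gives

$$\|k_b\|+h\|\nabla k_b\|\le C\Lambda,\qquad\|k_b-k_{b,\eta}\|+h\|\nabla(k_b-k_{b,\eta})\|\le C\eta\Lambda.\tag{A.8}$$

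**A.3. Deforming the proposal.** For $0<t\le h$ and $(x,p)\sim\mu$, consider the proposal with step $t$ and drift $b$:

$$y=x+tp-\tfrac12t^2b(x),\qquad p'=p-\tfrac t2\{b(x)+b(y)\},\qquad D=b(y)-b(x).$$

A star denotes the exchange of $x$ and $y$, so that $p^*=-p'$. Let $Q$ be the density of $(x,y)$, and put

$$\Delta=\log(Q/Q^*),\qquad J=Q\wedge Q^*=(1\wedge e^{-\Delta})Q.$$

Under $Q^*$, the pair $(y,-p')$ has law $\mu$ and $x$ is the proposal made from it. We shall use repeatedly that an estimate under either $Q$ or $Q^*$ is also an estimate under $J$.

MALA is the case $t=h$, $\theta=1$, where $R_n=-\Delta$ and $a_n=\int J$. From $\Delta=U(y)-U(x)+(|p'|^2-|p|^2)/2$ we find, in the coordinates $(x,y)$,

$$\begin{aligned}2\nabla_x\Delta&=D-t\nabla b(x)^\top p-2(F-b)(x),\\2\nabla_y\Delta&=D-t\nabla b(y)^\top p'+2(F-b)(y).\end{aligned}\tag{A.9}$$

Let $(q_t,p_t)$ solve $\dot q=p$, $\dot p=-F(q)$, started from $(x,p)$. This flow preserves $\mu$, is reversible, and is Lipschitz for $t\le1$. Couple $X$ to the proposal by $X_0=x$ and $W_{t^2}=tp$. The integral equations for $q$ and $X$, with stationarity and (A.4), give

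$$\|y-q_t\|+\|y-X_{t^2}\|\le C\omega.\tag{A.10}$$

For $t=h$ we write $Tg(x)=E[g(y)\mid x]$. Then $Tg=P_\tau g+O_\pi(\omega)$ for Lipschitz $g$.

We reach MALA along two successive paths. On the first, $\theta=0$ and $s=t$ grows from $0$ to $h$. On the second, $t=h$ and $s=\theta$ grows from $0$ to $1$.

LEMMA A.1. *Let $f$ and $\varphi$ be smooth, with $f,f',f'',\varphi,\nabla\varphi$ bounded. Along path $i$,*

$$\frac d{ds}E_Q[\varphi(x)f(\Delta)]=E_Q[\varphi(x)\,\Gamma_i\,(f'+f'')(\Delta)]+E_Q\langle\nabla\varphi(x),\zeta_i\rangle,$$

*where $\zeta_1=\frac t2f'(\Delta)D-f(\Delta)p$, $\ \zeta_2=\frac\tau2f'(\Delta)Z(y)$, and*

$$\begin{aligned}\Gamma_1&=\tfrac t4\big\{|D|^2-\langle D-2\nabla_x\Delta,\,D-2\nabla_y\Delta\rangle\big\},\\\Gamma_2&=\tfrac\tau2\big\{\langle Z(y),\nabla_x\Delta\rangle-\langle Z(x),\nabla_y\Delta\rangle\big\}.\end{aligned}$$

PROOF. Suppose that $\partial_sQ=-\mathrm{div}(Qv)$ and $\partial_sQ^*=-\mathrm{div}(Q^*v')$ on $\mathbb R^{2n}$. The derivatives of $Qf(\Delta)$ with respect to $Q$ and $Q^*$ are $f+f'$ and $-e^\Delta f'$. We integrate by parts, which is allowed because $\pi$ has all moments and the other factors grow polynomially. The derivative in question becomes

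$$E_Q\big[\varphi\,(f'+f'')\langle v-v',\nabla\Delta\rangle+\langle\nabla\varphi,fv+f'(v-v')\rangle\big].$$

On the second path take $v=(0,-\frac\tau2Z(x))$ and $v'=(-\frac\tau2Z(y),0)$. On the first take $v'=(-p'-tG(y),0)$ and

$$v=(0,\,p-tG(x))+t(\nabla_y\log Q,\,-\nabla_x\log Q).$$

The added field does not change $\mathrm{div}(Qv)$. We have $t\nabla_y\log Q=-p$ and $t\nabla_x\log Q=p-tF(x)-\frac12t^2M(x)^\top p$. Hence $v-v'=\frac t2(D,\,D-2\nabla_x\Delta)$, which gives $\Gamma_1$. □

**A.4. The first path.** Subscripts $x$ and $y$ indicate the point of evaluation. Put

$$A=D-tM_x^\top p,\qquad B=D-tM_y^\top p'=-A^*,\qquad Y=t\,\delta_p\{M_x(A-2Z_x)\}.$$

Then $2\nabla_x\Delta=A-2Z_x$ and $2\nabla_y\Delta=B+2Z_y$. Since $\nabla_pA=t(M_y-M_x^\top)$,

$$\langle D,A-2Z_x\rangle=\langle A,A-2Z_x\rangle+t^2\,\mathrm{tr}\{M_x(M_y-M_x^\top)\}+Y.$$

Inserting this identity and its starred version into $\Gamma_1$ gives

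$$\begin{aligned}\frac{4\Gamma_1}t={}&\tfrac12\big(|A|^2+|B|^2+|A-B|^2\big)-2\langle Z_x+Z_y,A-B\rangle\\&+4\langle Z_x,Z_y\rangle-t^2|M_y-M_x^\top|^2+Y+Y^*.\end{aligned}\tag{A.11}$$

Write $G_t=G(q_t)$, and likewise $Z_t$ and $M_t$. Define

$$\hat A=G_t-G_0-t\dot G_0,\qquad\hat B=G_t-G_0-t\dot G_t.$$

We have $\ddot G_0=\nabla^2G[p,p]-MF$. By (A.2), (A.4) and (A.8),

$$\|\ddot G_0\|^2=2\|\nabla^2G\|^2+4\|\mathcal LG\|^2\le C\Lambda^2/\tau^2.$$

Also $\|\dot M_0\|=\|\nabla^2G\|$. Stationarity, (A.7) and (A.10) now give

$$\begin{aligned}A&=\hat A+O_Q(\omega),&\|\hat A\|&=\|\hat B\|\le C(t/h)^2\Lambda,\\t(M_y-M_x^\top)&=t(M_t-M_0)+O_Q(\omega),&t\|M_t-M_0\|&\le C\Lambda.\end{aligned}\tag{A.12}$$

Similarly $Z_y=Z_t+O_Q(\omega)$, and $Y=O_Q(\Lambda)$ by (A.2) and (A.4). Finally, let

$$\Psi(u,\gamma)=\tfrac12\gamma^2\psi(u)-2\gamma(1-\gamma)ue^{-u}+(1-\gamma^2)(1-e^{-u}).$$

LEMMA A.2. *Suppose that $\Omega_n(\tau)$ is bounded. There is a deterministic function $\bar\Gamma_1(t)=O(t/\tau)$ such that*

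$$\int_0^h\!\!\int|\Gamma_1-\bar\Gamma_1|\,J\,dt\to0,\qquad2\int_0^h\bar\Gamma_1\,dt=\int\frac{\Psi(u,e^{-u})}\lambda\,d\nu-\frac{\tau^3}{24}\kappa_n(\tau)+o(1).$$

PROOF. By (A.4) we have $h\to0$, $\Lambda\le C/h$ and $\omega\le C$. Take $\eta=\sqrt h$.

*Concentration.* Apply (A.12) with step $\eta t$. It shows that $t\dot G_0$ and $t\dot G_t$ lie within $C\eta\Lambda$ in $L^2(\mu)$ of the $(C/\eta)$-Lipschitz maps

$$(G_{\eta t}-G_0)/\eta\qquad\text{and}\qquad(G_t-G_{t-\eta t})/\eta.$$

To treat $B$, let $z$ be the proposal with step $\eta t$ made from $(y,-p')$. Again by (A.12),

$$tM_y^\top p'=\{G(y)-G(z)\}/\eta+O_{Q^*}(\eta\Lambda+\omega/\eta).$$

By direct calculation, $z$ differs by $\eta(1-\eta)t^2D/2$ from the proposal with step $t-\eta t$ made from $(x,p)$. Hence $z=q_{t-\eta t}+O_Q(\omega)$, and so $B=\hat B+O_J(h^{-1/2})$.

In (A.11), drop $Y+Y^*$ and replace every other factor by its Hamiltonian counterpart. Each factor has norm $O(1/h)$, so the cost in $L^1(J)$ is $O(h^{-3/2})$. Each counterpart is within $O(h^{-1/2})$ of a $Ch^{-1/2}$-Lipschitz function of $(x,p)$. By (A.1), the resulting expression is within $O(h^{-3/2})$ of its mean in $L^1(\mu)$. Call this mean $4\bar\Gamma_1/t$. The first integral in the lemma is then $O(h^{1/2})$.

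*The mean.* Put $N(t)=\|\hat A\|^2$, $g_1(t)=E\langle G_0,G_t\rangle$ and $g_2(t)=E\langle Z_0,G_t-G_0\rangle$. The functions $g_1$ and $g_2$ are even, and

$$N=2g_1(0)-2g_1+2tg_1'-t^2g_1''(0).$$

Therefore $\|\hat A-\hat B\|^2=2t^2\{g_1''-g_1''(0)\}=tN'$. Similarly $E\langle Z_0+Z_t,\hat A-\hat B\rangle=2tg_2'$. Thus

$$4\bar\Gamma_1/t=N+\tfrac t2N'-4tg_2'+4E\langle Z_0,Z_t\rangle-t^2\|M_t-M_0\|^2.$$

Integrate by parts in $t$, and then replace $q_t$ by $X_{t^2}$ using (A.10). With $\Theta(r)=(M,(I-P_r)M)$, we obtain

$$\begin{aligned}2\int_0^h\bar\Gamma_1\,dt={}&\frac\tau4N(h)-\int_0^\tau\frac r2\Theta(r)\,dr\\&-2\tau(Z,P_\tau G)+\int_0^\tau(Z,P_r(2G+Z))\,dr+O(h).\end{aligned}\tag{A.13}$$

In the same way, $N(h)^{1/2}$ is within $C\omega$ of the norm of

$$G(X_\tau)-G(x)-M_xW_\tau=(P_\tau-I)G(x)+\int_0^\tau\{\nabla P_{\tau-r}G(X_r)-M_x\}\,dW_r.$$

By (A.7), replacing $\nabla P_{\tau-r}G$ by $P_{\tau-r}M$ changes that norm by at most $C\omega$. Itô's isometry gives

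$$N(h)=\|(I-P_\tau)G\|^2+\int_0^\tau\{2\Theta(\tau)-\Theta(2r)\}\,dr+O(1/h).\tag{A.14}$$

Next, $\Theta(r)=(M,\nabla(I-P_r)G)-(M,\mathcal C_rG)$. For $s\le2\tau$, the spectral theorem and (A.7) show that both $P_sM$ and $\nabla P_sG$ equal $P_\tau H+O_\pi(\Lambda/h)$. So (A.6) gives, for $r\le2\tau$ and with $\gamma=e^{-u}$,

$$\Theta(r)=\int2\lambda(1-e^{-r\lambda})\gamma^2\,d\nu-\frac r2\kappa_n(\tau)+O(\sqrt n).$$

Insert this into (A.14) and (A.13). The error is $O(h+\tau^2\sqrt n)=O(h)$. The coefficient of $\tau^3\kappa_n$ is $-\frac18+\frac1{12}=-\frac1{24}$. Against $\lambda^{-1}d\nu$, the first line of (A.13) contributes

$$\gamma^2\Big\{\frac u2(1-e^{-u}+u-2ue^{-u})-\frac{u^2}2+1-(1+u)e^{-u}\Big\}=\tfrac12\gamma^2\psi(u).$$

The second line contributes the other two terms of $\Psi$. □

**A.5. The second path.** Here $\nabla b$ has no uniform continuity, and we remove it by integration by parts.

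LEMMA A.3. *Let $t=h$, and let $g$ be a smooth Lipschitz vector field with $\|g\|\le C\Lambda$. Then*

$$2\langle g(y),\nabla_x\Delta\rangle=\langle g,\xi\rangle(y)+O_J(\Lambda)$$

*for a field $\xi=\xi_b+O_\pi(\omega)$, where $\xi_b=(I-P_\tau)b-2P_\tau(F-b)-k_b$.*

PROOF. We use (A.9). Apply the Gaussian Poincaré inequality under $Q^*$, given $y$. The terms not involving $\nabla b$ then equal

$$\langle g,\,b-Tb-2T(F-b)\rangle(y)+O_{Q^*}(h\Lambda).$$

The remaining term is minus

$$h\langle\nabla b(x)g(y),p\rangle=h\,\delta_p\{\nabla b(x)g(y)\}+\tau\,\mathrm{tr}\{\nabla b(x)\nabla g(y)\}.$$

The first summand is $O_Q(\Lambda)$, by (A.2) and (A.4).

Under $Q^*$ and given $y$, the trace is the divergence of $v=h^{-1}\nabla g(y)\{b(x)-Tb(y)\}$ in the Gaussian variable $z=-p'$. This field is centered and Lipschitz in $z$. Writing $\mathrm{div}\,v=\langle z,v\rangle-\delta_zv$ and using (A.1) and (A.2), we see that the trace has conditional variance at most $Cn$. So, with $\bar M=T\nabla b$, the second summand is $\tau\,\mathrm{tr}(\bar M\nabla g)(y)+O_{Q^*}(\Lambda)$.

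Let $\delta$ act on the columns of a matrix. Then

$$\mathrm{tr}(\bar M\nabla g)=\langle\delta\bar M,g\rangle-\delta(\bar Mg).$$

For a fixed vector $a$, Gaussian integration by parts and Bessel's inequality give $|\nabla(\bar Ma)|\le C|a|/h$. Hence $\tau\|\delta(\bar Mg)\|\le C\tau(\sqrt n+\Lambda/h)\le C\Lambda$.

It remains to show that $\tau\delta\bar M=k_b+O_\pi(\omega)$. Note that $k_b=\tau\delta\{(\nabla P_\tau b)^\top\}$, and that $\nabla P_\tau b$ is symmetric up to the term $\theta\mathcal C_\tau F+(1-\theta)\mathcal C_{2\tau}F$. By (A.2) and (A.7), it suffices to prove

$$\|\bar M-\nabla P_\tau b\|+\|\nabla\bar M-\nabla^2P_\tau b\|\le Ch\sqrt n.\tag{A.15}$$

Gaussian integration by parts gives $\bar M(x)=\tau^{-1}E[b(y)\otimes W_\tau\mid x]$ and $\nabla\bar M=\Xi\,(I-\frac\tau2\nabla b)$, where

$$\Xi=T\nabla^2b=\tau^{-2}E[b(y)\otimes(W_\tau\otimes W_\tau-\tau I)\mid x].$$

Also $\Xi=h^{-1}E[\nabla b(y)\otimes p\mid x]$, so $|\Xi|\le C\sqrt n/h$ and $|\nabla\bar M-\Xi|\le Ch\sqrt n$.

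Now replace $b(y)$ by $b(X_\tau)$ in the formulas for $\bar M$ and $\Xi$. By Bessel's inequality and (A.10), the errors are $O_\pi(\omega/h)$ and $O_\pi(\omega/\tau)$, both admissible. By martingale representation, the first expression becomes the average over $0<r<\tau$ of

$$P_r\nabla P_{\tau-r}b=\nabla P_\tau b+\mathcal C_rP_{\tau-r}b.$$

Applying the representation twice, the second becomes the symmetrized average over $0<s<r<\tau$ of

$$P_s\nabla P_{r-s}\nabla P_{\tau-r}b=\nabla^2P_\tau b+P_s\nabla\mathcal C_{r-s}P_{\tau-r}b+\nabla\mathcal C_sP_{\tau-s}b+\mathcal C_s\nabla P_{\tau-s}b.$$

By (A.7), the very last term has norm at most $Cs\sqrt{n/(\tau-s)}$, and every other commutator term has norm at most $Ch\sqrt n$. Averaging gives (A.15). □

## APPENDIX B: PROOFS

We first relate $S_n$ to $a_n$. For $\tau\le1$,

$$\frac{|y-x|^2}{\tau n}=1+\frac{\tau\|F\|^2}{4n}+O_Q(n^{-1/2}).$$

For every $\tau$, both $|x|$ and $|y|$ have $L^4(J)$ norm $O(\sqrt n)$. Therefore

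$$S_n=\tau a_n\{1+O(\tau)\}+O(\tau n^{-1/2})\quad(\tau\le1),\qquad S_n\le C\sqrt{a_n}\quad(\tau>0).\tag{B.1}$$

By (2.2), the term $\tau n^{-1/2}$ is $o(\tau_n)$ whenever $\tau\to0$.

PROOF OF THEOREM 1. *Cases* (i) *and* (ii). Here $\Omega_n(\tau)$ is bounded. From $\psi(u)\le Cu(1-e^{-u})^2$ and (A.4) we get $|V_n(\tau)|\le C\Omega_n(\tau)$. So (ii) follows from (i) and (B.1).

The two terms of $\Gamma_2$ are exchanged by the star, and $J$ is symmetric. Apply Lemma A.3 with $g=Z$. Then use (A.8) with $\eta=\sqrt h$, and (A.1), to replace $\langle Z,\xi_b\rangle$ by its mean. Uniformly in $\theta$, this gives

$$\int|\Gamma_2-\bar\Gamma_2|\,J=O(\sqrt h),\qquad\bar\Gamma_2=\tfrac\tau2(Z,\xi_b)=O(1).$$

The field $b$ is obtained from $F$ by the spectral multiplier $\gamma_\theta=e^{-u}+\theta(1-e^{-u})$. Also

$$\partial_\gamma\Psi=u\{\gamma(1-e^{-u}-2ue^{-u})-2(1-\gamma)e^{-u}\}.$$

Comparing with the definition of $\xi_b$, we find

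$$2\bar\Gamma_2=\frac d{d\theta}\int\frac{\Psi(u,\gamma_\theta)}\lambda\,d\nu.$$

Since $\Psi(u,1)=\psi(u)/2$, Lemma A.2 shows that the integral of $2\bar\Gamma$ over both paths is $V_n(\tau)+o(1)$.

We prove the limit theorem with a weight, for use in Theorem 4. Let $1\le\varphi_n\le C$ be smooth, with bounded gradient and $h\|\nabla\varphi_n\|\to0$. Let $f$ be smooth with $f'$ compactly supported, and set

$$f_r(z)=Ef\big(z+\mathcal N(r/2,r)\big).$$

Then $2\partial_rf_r=f_r'+f_r''$. For bounded $r\ge0$ we also have $|f_r'+f_r''|(z)\le C(1\wedge e^{-z})$.

Let $r(s)$ be $r_0$ minus the integral of $2\bar\Gamma$ accumulated so far, with the constant $r_0$ so large that $r(s)\ge0$. By Lemma A.1,

$$\Big|\frac d{ds}E_Q[\varphi_nf_{r(s)}(\Delta)]\Big|\le C\int|\Gamma_i-\bar\Gamma_i|\,J+E_Q|\langle\nabla\varphi_n,\zeta_i\rangle|.$$

Write $D=A+tM_x^\top p$ and recall that $p$ is independent of $x$. The last term then integrates to at most $Ch\|\nabla\varphi_n\|$ over each path. Since $\Delta\to0$ as $t\to0$, we conclude that for MALA

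$$E_Q[\varphi_nf_{r_0-V}(\Delta)]-E[\varphi_n]\,f_{r_0}(0)\to0.$$

Thus, under the probability $\varphi_nQ/E\varphi_n$, the sum of $\Delta$ and an independent $\mathcal N((r_0-V)/2,r_0-V)$ variable converges to $\mathcal N(r_0/2,r_0)$. Dividing characteristic functions shows that $V\ge0$ and that

$$\Delta\Rightarrow\mathcal N(V/2,V)\quad\text{under }\varphi_nQ/E\varphi_n.\tag{B.2}$$

Taking $\varphi_n=1$ and integrating $1\wedge e^{-\Delta}$ proves (i).

*Case* (iii), $\tau\ge n^{-0.3}$. The definitions of $y$ and $p'$ give, for every $\tau>0$,

$$\begin{aligned}\tfrac14h^3|F(x)|^2={}&\langle y,p'\rangle-\langle x-\tau F(x),p\rangle-h(|p|^2-n)\\&+\tfrac h2\{\langle x,F(x)\rangle-n\}+\tfrac h2\{\langle y,F(y)\rangle-n\}.\end{aligned}$$

By (A.1), each term on the right has $L^m$ norm at most $C_m(1+\tau)\sqrt n$ under $Q$ or under $Q^*$. Also $|F|^2$ is within $C_m\sqrt n$ of $\|F\|^2\ge cn$ in $L^m$. Taking $L^m(J)$ norms gives

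$$a_n^{1/m}h^3n\le C_m(1+h^3)\sqrt n.$$

Hence $a_n$ decays faster than every power of $n$. By (B.1), so does $S_n$.

*Case* (iii), $\tau\le n^{-0.3}$. Now $\omega=o(1/h)$ and $\Lambda\ge1/h$. Take $b=F$, and put

$$k=k_F,\qquad\tilde Z=F-TF,\qquad\chi=(1+|\tilde Z|^2/\Lambda^2)^{-1/2}.$$

The field $\chi\tilde Z$ is Lipschitz and bounded by $\Lambda$, and $|\nabla\chi|\le C/\Lambda$. Let $v=(\chi\tilde Z,\chi k)$, evaluated at $y$. Since $\tilde Z=Z+O_\pi(\omega)$, Lemma A.3 gives

$$2\langle\chi\tilde Z,\nabla_x\Delta\rangle=\chi\langle\tilde Z,\tilde Z-k\rangle+O_J(\Lambda+\Lambda\omega).$$

Conditioning on $y$ in (A.9) gives

$$2\langle\chi k,\nabla_y\Delta\rangle=\chi\langle k,\tilde Z\rangle+O_{Q^*}(h\Lambda).$$

Moreover $|\tilde Z|=\Lambda+O_\pi(1+\omega)$ by (A.1). Adding the two displays,

$$2\langle v,\nabla\Delta\rangle=\Lambda^2/\sqrt2+O_J(\Lambda+\Lambda\omega).\tag{B.3}$$

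The divergence of $v$ with respect to $Q^*$ is

$$\Upsilon=-\frac{\mathrm{div}(Q^*v)}{Q^*}=\chi\,\delta k-\langle\nabla\chi,k\rangle+h^{-1}\chi\langle k-\tilde Z-\tfrac\tau2Hk,\,p'\rangle.$$

For fixed $\eta$, the variables $|k_{F,\eta}|/\Lambda$ and $h\,\delta k_{F,\eta}/\Lambda$ are bounded in $L^4$, by (A.1) and (A.3). With (A.2) and (A.8), this shows that the variables $(h\Upsilon/\Lambda)^2$ are uniformly integrable under $Q^*$.

Let $\varsigma(z)=e^z/(1+e^z)$. Integration by parts gives

$$\int\varsigma'(\Delta)\langle v,\nabla\Delta\rangle\,Q^*=\int\varsigma(\Delta)\,\Upsilon\,Q^*.$$

The measure $\varsigma(\Delta)Q^*$ is symmetric and lies between $J/2$ and $J$. Since $\varsigma'(z)=\varsigma(z)\varsigma(-z)$, the measure $\varsigma'(\Delta)Q^*$ is at most $J$ and has mass at least $a_n/4$. By (B.3) and the Cauchy–Schwarz inequality,

$$a_n\Omega_n(\tau)\le C\int(h\Upsilon/\Lambda)^2J+o(1).$$

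The right side is bounded and $\Omega_n(\tau)\ge\tau/\tau_n\to\infty$, so $a_n\to0$. Uniform integrability then makes the right side tend to zero. Hence $\tau a_n=o(\tau_n)$, and (B.1) completes the proof. □

PROOF OF THEOREM 2. Differentiation gives

$$\psi'(u)/u^2=2e^{-u}+\int_0^1te^{-tu}\,dt,\tag{B.4}$$

which is positive and decreasing. So $\psi(u)/u^3$ is decreasing, $u\psi'\le3\psi$, and $0<\beta_*\le1$.

Let $m_n$ be the image of $\tau_n(1-e^{-\tau_n\lambda})^2\nu_n(d\lambda)$ under $\lambda\mapsto\tau_n\lambda$. This is a probability measure, and along a subsequence it converges on $[0,\infty]$. The integral in $V_n(l\tau_n)$ equals

$$\int\frac{\psi(lu)}{2u(1-e^{-u})^2}\,m_n(du).$$

The integrand extends continuously to $(l,u)\in(0,\infty)\times[0,\infty]$, with value $5l^3/12$ at $u=0$ and $l/2$ at $u=\infty$.

By the spectral theorem and (A.7), $\|P_{l\tau_n}H-P_{\tau_n}H\|=O(1/\tau_n)$, locally uniformly in $l$. Hence

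$$\tau_n^3|\kappa_n(l\tau_n)-\kappa_n(\tau_n)|=O(\tau_n^2\sqrt n)\to0.$$

Pass to a subsequence on which the bounded sequence $\tau_n^3\kappa_n(\tau_n)$ converges. We obtain (2.4) with $c_1\ge0$, $\varrho\ge0$ and $c_3$ real.

Dominated convergence gives $V(l)/l^3\to c_3$ as $l\to\infty$. Since $V\ge0$ by Theorem 1(i), we get $c_3\ge0$. If $V$ vanished identically, a diagonal argument would give $l_n\to\infty$ with $a_n(l_n\tau_n)\to1$, contradicting Theorem 1(iii). The limit of $S_n$ follows from Theorem 1(i) and (B.1). □

PROOF OF THEOREM 3. By Theorems 1 and 2, applied along subsequences, $\sup_\tau S_n\asymp\tau_n$ and $\tau_n^*\asymp\tau_n$. Take a subsequence on which (2.4) holds and $\tau_n^*/\tau_n\to l^*$. Then $l^*$ maximizes $l\,\Phi(-z(l))$, where $z=\sqrt V/2$.

By (2.4) and (B.4), $V$ is continuously differentiable and $\beta=l^*V'(l^*)/V(l^*)$ lies in $[\beta_*,3]$. The first-order condition at $l^*$ is $\beta z\Phi'(z)=2\Phi(-z)$. So the limiting acceptance rate is $a_\beta$. Finally, $a_\beta$ increases with $\beta$, because $z\Phi'(z)/\Phi(-z)$ increases with $z$. □

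PROOF OF THEOREM 4. Let $\Pi$ be the MALA kernel, $a(x)$ the acceptance probability from $x$, and $N_k$ the number of acceptances in the first $k$ steps.

*The clock.* Let $k=k(n)\to\infty$ and $g=a(\cdot)-a_n$. The variance of $k^{-1}\sum_{j<k}g(x_j)$ is $(g,\bar g)$, where

$$\bar g=k^{-2}\sum_{i,j<k}\Pi^{|i-j|}g.$$

We have $|\bar g|\le1$, and summation by parts gives $|(I-\Pi)\bar g|\le C/k$. So $\bar g(y)-\bar g(x)\to0$ in $L^2(J)$. Since $\Delta$ is tight, the same holds in $L^2(Q)$.

Consequently $\|T\bar g-\bar g\|\to0$ and, by Bessel's inequality, $h\|\nabla T\bar g\|\to0$. Applying (B.2) along subsequences with $\varphi_n=2+T\bar g$ gives $(g,\bar g)\to0$. Also, $N_k-\sum_{j<k}a(x_j)$ is a martingale with variance at most $k$. Hence $N_k/k-a_n\to0$ in probability. By monotonicity,

$$\tau\max_{k\le t_0/\tau}|N_k-ka_n|\to0\quad\text{in probability}.\tag{B.5}$$

*The moves.* Given the state $x$ and acceptance, $p$ has density at most $1/a(x)$ with respect to $\mathcal N(0,I_n)$. Talagrand's inequality [14] bounds the squared Wasserstein distance to the standard Gaussian by twice the relative entropy. So $p$ can be coupled with a standard Gaussian $\bar p$ such that

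$$E|p-\bar p|^2\le2\log(1/a(x)).$$

The variables $\bar p$ at successive acceptances are i.i.d. and independent of $x_0$. Use the vectors $h\bar p$ as the increments of $W$ on the grid $\tau\mathbb N$, fill in with independent Brownian bridges, and set $X_0=x_0$.

Since $a\sqrt{2\log(1/a)}\le1$, the expected discrepancy in the noise is at most $h$ per iteration. Each increment of $X$ differs from an Euler step by $O(\omega)$ in $L^2$. Gronwall's lemma gives

$$E\max_{k\le t_0/\tau}|x_k-X_{\tau N_k}|\le C(h+\omega)/\tau=O(n^{1/3}).$$

Finally, $E|X_t-X_s|^4\le Cn^2|t-s|^2$ on bounded intervals. By Kolmogorov's criterion, $X/\sqrt n$ is equicontinuous in probability, uniformly in $n$. The theorem now follows from (B.5). □

PROOF OF THEOREM 5. (i) We may take $m\ge1$. For $\tau=c_m\tau_n/\log n$ and large $n$, we have $\Omega_n(\tau)\le c_m/\log n$ and $\Lambda\ge n^{1/7}$.

*Rejections with drift $G$.* Consider the first path. The functions $|Z_x|$ and $t|M_y-M_x^\top|$ are Lipschitz in $(x,p)$. The function $|A|$ is Lipschitz in $p$, and $E[|A|^2\mid x]^{1/2}$ is Lipschitz in $x$ by (A.7). By (A.1) and (A.12), each of the three functions is at most $C\Lambda$ plus a term bounded in every $L^j(Q)$. Then $\|Y\|_j\le C_j\Lambda$ by (A.3). So (A.11) and the symmetry of $J$ show that

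$$\int(|\Gamma_1|-Ct\Lambda^2)_+\,J$$

decays faster than every power of $n$, uniformly in $t$.

Let $\iota$ be smooth, odd and nondecreasing, equal to the identity on $[-1,1]$ and constant on $[2,\infty)$. Put $\epsilon=1/48$, $\vartheta=\epsilon^{-1}(m+3)\log n$ and $f=\cosh(\vartheta\iota)$. Then $|f'+f''|\le C\vartheta^2f\,1_{[-2,2]}$, and $f$ is bounded by a power of $n$. Lemma A.1 and Gronwall's lemma give, at $t=h$,

$$Ef(\Delta)\le2\exp\{C\vartheta^2\Omega_n(\tau)\}\le2n,$$

provided that $c_m$ is small. Indicating the drift by a subscript, we get $Q_G(|\Delta_G|>\epsilon)\le4n^{-m-2}$.

*Rejections with drift $F$.* Let $\ell=\log(Q_F/Q_G)$, so that $\Delta_F=\ell+\Delta_G-\ell^*$. Under either law and given $x$, the variable $\ell$ is Gaussian with variance $\tau|Z_x|^2/4$ and mean plus or minus half of that. So, for small $c_m$, the event $|\ell|>\epsilon$ has probability $O(n^{-m-2})$ under both laws. We have $Q_F\le2Q_G$ on $\{|\ell|\le\epsilon\}$, and $Q_G\le2Q_G^*$ on $\{|\Delta_G|\le\epsilon\}$. It follows that

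$$Q_F(|\Delta_F|>3\epsilon)=O(n^{-m-2}).$$

Hence $a(x)\ge7/8$ on a set $\mathcal G$ whose complement has measure $O(n^{-m-2})$.

*Conductance.* The rest is the standard argument of [9]. For $x,x'\in\mathcal G$ with $|x-x'|\le ch$, the laws $\Pi(x,\cdot)$ and $\Pi(x',\cdot)$ are within $1/2$ in total variation. Let $\mathcal S$ be a set with $\pi(\mathcal S)\le1/2$, and let $\mathcal F$ be the stationary flow out of it. Let $\mathcal S_1\subset\mathcal S$ and $\mathcal S_2\subset\mathcal S^c$ consist of the points of $\mathcal G$ that change side with probability below $1/4$. These sets are at distance at least $ch$. The remaining set $\mathcal S_3$ has measure at most $8\mathcal F+\pi(\mathcal G^c)$.

By the Buser–Ledoux inequality [8], a Poincaré inequality together with $H\ge-LI$ bounds the Cheeger constant below in terms of $L$ and $C_P$ alone. Thus $\pi(\mathcal S_3)\ge ch\min_{i=1,2}\pi(\mathcal S_i)$, and so

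$$\mathcal F\ge ch\,\pi(\mathcal S)-Cn^{-m-2}.$$

The $s$-conductance $\Phi_s$ with $s=n^{-m}$ is therefore at least $ch$. By [9], a lazy reversible chain with a $w$-warm start is within $ws+w(1-\Phi_s^2/2)^k$ of equilibrium after $k$ steps. This proves (i).

(ii) Some coordinate has mean squared jump at most $S_n(\tau)$, which is at most $C\tau_n$ by Theorem 3. By reversibility, its mean squared displacement after $k$ steps is at most $Ck\tau_n$. Its marginal density is bounded by $E|\partial_iU|\le\sqrt L$, so its quartiles are at least $c$ apart.

Start from $\pi$ conditioned on this coordinate being below its lower quartile. If the chain is within $1/8$ of $\pi$ at step $k$, the coordinate exceeds its upper quartile with probability at least $1/8$. Hence $c^2/32\le Ck\tau_n$. □

PROOF OF PROPOSITION 1. By (A.2),

$$4\|\mathcal LF\|^2=\|\nabla^3U\|^2+E\,\mathrm{tr}\,H^3,$$

so $48K_n=2\|\nabla^3U\|^2+12\|\mathcal LF\|^2$. Also $\|\mathcal LF\|^2=\int\lambda^2d\nu\ge cn$. Hence

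$$K_n\asymp\|\mathcal LF\|^2\asymp n+\|\nabla^3U\|^2.$$

Since $\Omega_n(\tau)\le\tau^3\|\mathcal LF\|^2$, we get $\tau_n\ge cK_n^{-1/3}$. With (2.2), this proves (i).

For (ii), use $\nabla\mathcal LF=\mathcal LH-H^2/2$ and (A.2):

$$2\int\lambda^3d\nu=\|\nabla\mathcal LF\|^2\le C(\|\nabla^4U\|^2+K_n)=o(K_n^{4/3}).$$

Let $\tau\asymp K_n^{-1/3}$. Expanding the integrands in (2.1) and (2.3) gives

$$\Omega_n(\tau)=\tau^3\|\mathcal LF\|^2+o(1),\qquad V_n(\tau)=\tfrac5{12}\tau^3\|\mathcal LF\|^2-\tfrac1{24}\tau^3\kappa_n(\tau)+o(1).$$

The first relation shows that $\tau_n\asymp K_n^{-1/3}$. Since $\|P_\tau H-H\|\le h\|\nabla^3U\|$,

$$\tau^3|\kappa_n(\tau)-E\,\mathrm{tr}\,H^3|\le C\tau^3h\sqrt{nK_n}\to0.$$

Hence $V_n(\tau)=\tau^3K_n+o(1)$. The limit curve is cubic, so $\beta=3$ in the proof of Theorem 3. □

PROOF OF PROPOSITION 2. Let $\zeta^2=2n^{\rho-1}$. With independent standard Gaussians $g_\varepsilon,g'_\varepsilon$, put

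$$\phi(x)=2^{-n/2}\sum_{\varepsilon\in\{\pm1\}^n}\big\{g_\varepsilon\cos(\zeta\langle\varepsilon,x\rangle)+g'_\varepsilon\sin(\zeta\langle\varepsilon,x\rangle)\big\}.$$

Consider the Gaussian process $\zeta^{-k}\nabla^k\phi(x)[v,\dots,v]$, indexed by $\zeta x\in[0,2\pi]^n$ and $|v|\le1$. By Khintchine's inequality, its canonical metric is at most $C_k(\zeta|x-x'|+|v-v'|)$. Dudley's entropy bound gives

$$E\sup_x\|\nabla^k\phi\|_{\rm op}\le C_k\zeta^k\sqrt{n\log n}.$$

This tends to zero for $k\ge2$, because $\rho<1/2$. After enlarging the $C_k$, Markov's inequality shows that the suprema obey these bounds for all $k$ at once, with probability at least $0.9$. Condition 1 then holds for large $n$ with $L=C_P=2$.

Let $\gamma_n$ be the standard Gaussian measure. For each $x$, the vector $\nabla\phi(x)\sim\mathcal N(0,\zeta^2I_n)$ is independent of $\phi(x)\sim\mathcal N(0,1)$. Hence, with probability at least $0.9$,

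$$\int e^{-\alpha\phi}\,\Big|\frac{|\nabla\phi|^2}{2n^\rho}-1\Big|\,d\gamma_n\le Cn^{-1/2}.$$

With probability $1/2$ we have $\int\phi\,d\gamma_n\le0$, and then $\int e^{-\alpha\phi}d\gamma_n\ge1$ by Jensen's inequality. Let $\phi_n$ be a realization in all three events. The field $f=\alpha\nabla\phi_n$ satisfies $\|f\|^2\sim2\alpha^2n^\rho$.

The Laplacian of $f$ is $-2n^\rho f$. Therefore

$$\|(n^{-\rho}\mathcal L+I)f\|=\tfrac12n^{-\rho}\|(\nabla f)F\|=O(\sqrt{\log n})=o(\|f\|).$$

So the normalized spectral measure of $f$ concentrates at $\lambda\sim n^\rho$.

Now let $\tau\sim ln^{-\rho}$. The integrals in (2.1) and (2.3) are squared seminorms of $F=x+f$, with multipliers at most $C\tau\min(1,u^2)$. For the summand $x$ they are at most $C\tau^3\|\mathcal Lx\|^2=O(\tau^3n)$, which tends to zero. Likewise $\tau^3\kappa_n\to0$. Hence

$$\Omega_n(\tau)\to2\alpha^2l(1-e^{-l})^2,\qquad V_n(\tau)\to\alpha^2\psi(l).$$

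The first limit gives $\tau_n\asymp n^{-\rho}$. □
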